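\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\df}{\mathfrak d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\av}{\operatorname{av}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{mainI}{Main Theorem I}
\newtheorem*{mainII}{Main Theorem II}
\numberwithin{equation}{section}

\begin{document}
\title{The constrained Willmore conjecture for rectangular tori in arbitrary codimension}
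\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that a torus immersed in $\R^n$ with conformal modulus $a+ib$, $b\ge1$, has at least the Willmore energy of an explicit torus of revolution of modulus $ib$. This torus is homogeneous for $b\le\sqrt3$ and a two-lobed Delaunay torus for $b>\sqrt3$. It is the unique minimizer in its conformal class, in every codimension.
\end{abstract}

{\bf Mathematics Classification:} 53C42 (Primary), 53A31, 49Q10 (Secondary)

\section{Introduction}

The Willmore energy of a smooth immersion $F:T^2\to\R^n$, $n\geq3$, with mean curvature vector $H$ is
$$\cW(F):=\int_{T^2}|H|^2\,{\rm darea}.$$
It is M\"obius invariant, and it equals $\int(1+|H|^2)\,{\rm darea}$ when $F$ is regarded as an immersion into $S^n$. The induced metric is conformal to exactly one of the flat tori $\R^2/\Lambda_{ab}$, where
$$\Lambda_{ab}:=2\pi\bigl(\Z(1,0)+\Z(a,b)\bigr),\qquad 0\le a\le\tfrac12,\quad a^2+b^2\ge1,\quad b>0.$$
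We call $a+ib$ the modulus of $F$. The classes with $a=0$ are called rectangular.

The Willmore conjecture \cite{Wil} asserts that $\cW(F)\ge2\pi^2$. Li and Yau \cite{LY} showed $\cW(F)\ge2\pi^2/b$, which covers $b\le1$, and Montiel and Ros \cite{MR} enlarged this set of moduli. For an induced metric $e^{2u}g_0$ with $g_0$ flat, Ammann \cite[Lemma 2.6]{Amm} proved
\begin{equation}\label{ammann}
\cW(F)\ge e^{-2\operatorname{osc}u}\,\pi^2\Bigl(b+\frac1b\Bigr).
\end{equation}
From this he deduced the conjecture for tori whose Gaussian curvature is small in $L^p$. Marques and Neves \cite{MN} proved the conjecture for $n=3$, and Ni and Wang \cite{NW} have just proved it for all $n$.

The bound $2\pi^2$ is attained only in the square class. A finer problem is to find the least energy in a given conformal class. For rectangular classes there are natural candidates $F_b$ in $S^3$. For $1\le b\le\sqrt3$ let $F_b$ be the product of two circles whose radii have ratio $b$. At $b=\sqrt3$ a family of rotational tori of constant mean curvature branches off, the two-lobed Delaunay tori. For $b>\sqrt3$ let $F_b$ be the member of this family with modulus $ib$. The following statement can be found in \cite{HHNb}; see also \cite{HN,HP}.

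\begin{conjecture}\label{conj}
For all $b\ge1$ and all $n\ge3$ the torus $F_b$ minimizes $\cW$ among the immersions $T^2\to\R^n$ of modulus $ib$.
\end{conjecture}

Ndiaye and Sch\"atzle \cite{NS} proved this for $b$ in a neighbourhood of $1$ which is not explicit and depends on $n$. Heller, Heller and Ndiaye \cite{HHNb} showed that the tori $F_b$ are stable in $S^3$. For $n=3$, proofs by integrable systems have been announced in the preprints \cite{Sch,HHNa}; we do not use them. At the other end of the moduli space, Kuwert and Li \cite{KL} and Rivi\`ere \cite{Riv} showed that $\liminf\cW\ge8\pi$ as $b\to\infty$.

In this article we prove Conjecture~\ref{conj}. The energy $w(b):=\cW(F_b)$ is computed in section~\ref{examples}. We have
$$w(b)=\pi^2\Bigl(b+\frac1b\Bigr)\qquad\text{for }1\le b\le\sqrt3.$$
For $b>\sqrt3$ there is exactly one pair $0<q<1<p$ with
\begin{equation}\label{pq}
\int_0^{2\pi}\!\frac{d\phi}{\sqrt{p^2-q^2\sin^2\phi}}=\pi b,\qquad
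\int_0^{2\pi}\!\frac{\sqrt{(1-q^2)(p^2-1)}\;d\phi}{(1-q^2\sin^2\phi)\sqrt{p^2-q^2\sin^2\phi}}=\pi,
\end{equation}
and $w(b)$ is $2\pi$ times the perimeter of the ellipse with semi-axes $(p\pm q)/2$. The function $w$ increases strictly from $2\pi^2$ to $8\pi$.

\begin{mainI}
Every immersion $F:T^2\to\R^n$ of modulus $a+ib$ with $b\ge1$ satisfies
$$\cW(F)\ge w(b).$$
\end{mainI}

\begin{mainII}
Equality holds if and only if $a=0$ and $F$ coincides with $F_b$ up to a M\"obius transformation and a reparametrization.
\end{mainII}

Thus the factor $e^{-2\operatorname{osc}u}$ in \eqref{ammann} can be omitted for $1\le b\le\sqrt3$, and it cannot be omitted for any larger $b$. Together with the inequality of Li and Yau, the main theorems contain the theorems of \cite{Amm} and \cite{NW}. They improve the constant $2\pi^2$ for every $b>1$, and $w(b)$ is the best bound that depends on $b$ alone. We do not determine the minimum in the classes with $a\ne0$.

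We take from Ni and Wang \cite{NW} the idea of averaging $F$ over parallel closed geodesics of the flat torus, which gives a curve of centres and a radius function, and of using the Poincar\'e inequality on each geodesic. They work in one balanced M\"obius gauge and estimate the Gauss map. Here the gauge changes from one geodesic to the next and is chosen by a fixed point argument. This reduces the problem to a variational problem for closed curves in hyperbolic space, without loss for any of the tori $F_b$.

\section{Reduction to closed curves in hyperbolic space}

This section derives the main theorems from Theorem~\ref{curvethm}, Lemma~\ref{major} and Proposition~\ref{elastica}, which are proved in the later sections.

Let $\Hy^N$ be the set of future unit timelike vectors in Minkowski space $(\R^{N,1},\ip\cdot\cdot)$. For tangent vectors of $\Hy^N$ we write the product with a dot, and $|V\wedge\xi|^2=|V|^2|\xi|^2-(V\cdot\xi)^2$. Fix $b\ge1$ and put $L:=2\pi b$. A \emph{closed curve} is a map $\Ga\in W^{1,2}(\R/L\Z,\Hy^N)$. We write $V:=\Ga'$ and $s:=|V|$, and $D$ is the covariant derivative along $\Ga$. Integrals without further specification are taken over $y\in\R/L\Z$.

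A \emph{test pair} along $\Ga$ consists of a measurable function $A$ and a $W^{1,2}$ vector field $\xi$, with values in the convex set
$$\cT:=\{(A,\xi)\mid 0\le 2A\le1-|\xi|^2\}.$$
For $\eta\in[0,1]$ we define
\begin{align*}
E_\eta(\Ga,A,\xi)&:=\int A(1-s^2)-|V\wedge\xi|^2-V\cdot D\xi-(\eta-A)_+,\\
\cE_\eta(\Ga)&:=\sup\{E_\eta(\Ga,A,\xi)\mid(A,\xi)\text{ a test pair}\}.
\end{align*}
The functional $E_\eta$ is concave in $(A,\xi)$. The parameter $\eta$ is needed only for the equality case. If $\Ga\in W^{2,2}$ has unit speed and curvature $k$, completing the square gives
\begin{equation}\label{upper}
\cE_\eta(\Ga)\le\frac14\int k^2.
\end{equation}
Theorem~\ref{curvethm} states that for some $\eta>0$ all closed curves satisfy $\cE_\eta(\Ga)\ge w(b)/2\pi$.

A second closed curve $\ga$ and a function $\alpha$ determine
\begin{equation}\label{pair}
r:=-1/\ip\Ga\ga,\qquad \xi:=r\ga-\Ga,\qquad A:=\alpha r^2.
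\end{equation}
Then $1-|\xi|^2=r^2$, so $(A,\xi)$ is a test pair if $0\le\alpha\le\frac12$. Every test pair with $|\xi|<1$ arises in this way. We write $E_\eta(\Ga;\alpha,\ga)$ for the corresponding value of $E_\eta$. With $\rho=r'/r$ and $\beta=V\cdot\xi$ one finds $\ip{r\Ga}{\ga'}=\rho-\beta$ and $\ip{(r\Ga)'}{\ga'}=\rho^2-2\rho\beta+s^2+V\cdot D\xi$. Hence
\begin{equation}\label{Egamma}
E_0(\Ga;\alpha,\ga)=\int r^2\bigl(\alpha+(1-\alpha)s^2\bigr)+\ip{r\Ga}{\ga'}^2-\ip{(r\Ga)'}{\ga'}.
\end{equation}
If $\ga$ is a constant $o$, we write $r\Ga=o+U$ with $U\perp o$. Then $U$ is the Klein coordinate of $\Ga$, and $Z:=(U,r)\in S^N$ is its coordinate in the hemisphere model centred at $o$. We have $|Z'|=rs$ and
\begin{equation}\label{Econst}
E_0(\Ga;\alpha,o)=\int\alpha r^2+(1-\alpha)|Z'|^2.
\end{equation}

Now let $F:\R^2/\Lambda_{ab}\to S^n$ be a conformal immersion with metric $e^{2u}(dx^2+dy^2)$, and let $X_0:=(1,F)$ be its lift to the light cone of $\R^{n+1,1}$. We denote the mean over $x\in\R/2\pi\Z$ by $\av$. For $\ga\in\Hy^{n+1}$ put
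$$X:=-X_0/\ip{X_0}\ga=\ga+f.$$
Here $f$ is a unit vector orthogonal to $\ga$; it represents $F$ in the M\"obius gauge centred at $\ga$. Since no circle $F(\cdot,y)$ is constant, $\av X$ is timelike, and we write
$$\av X=r\,\Phi_y(\ga),\qquad\Phi_y(\ga)\in\Hy^{n+1},\quad r>0.$$
The map $\Phi_y$ is smooth and $L$-periodic in $y$. The number $r$ agrees with \eqref{pair} for $\Ga=\Phi_y(\ga)$, and $r^2=\av|f-\av f|^2$. By the Poincar\'e inequality
$$\df(y,\ga):=\av|f_x|^2-r^2\ge0,$$
with equality only if $f-\av f$ is a linear combination of $\cos x$ and $\sin x$.

\begin{lemma}\label{moving}
Let $\ga:\R/L\Z\to\Hy^{n+1}$ and $\alpha:\R/L\Z\to[0,1]$ be smooth, and let $\Ga(y):=\Phi_y(\ga(y))$. Then
$$\frac{\cW(F)}{2\pi}\ge E_0(\Ga;\alpha,\ga)+\int\alpha\,\df(y,\ga(y)).$$
\end{lemma}

\begin{proof}
Let $\Delta=\partial_x^2+\partial_y^2$ and $h:=-\ip{X_0}\ga$. The vector $\Delta X_0$ is orthogonal to $\partial_xX_0$ and $\partial_yX_0$, and
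$$\ip{\Delta X_0}{X_0}=-2e^{2u},\qquad\ip{\Delta X_0}{\Delta X_0}=4e^{4u}(1+|H|^2).$$
So $\frac12e^{-2u}\Delta X_0-\ga/h$ lies in $X_0^\perp$, where the product is positive semidefinite. Bessel's inequality for this vector and the orthonormal pair $e^{-u}\partial_xX_0$, $e^{-u}\partial_yX_0$ gives
\begin{align*}
(1+|H|^2)e^{2u}&\ge\frac{e^{2u}}{h^2}+\frac{\ip{\Delta X_0}\ga}h+\frac{|\ip{\nabla X_0}\ga|^2}{h^2}\\
&=\frac{e^{2u}}{h^2}+\ip X{\ga'}^2-\ip{X_y}{\ga'}+\operatorname{div}\frac{\ip{\nabla X_0}\ga}h.
\end{align*}
The divergence integrates to zero over the torus. By conformality,
$$e^{2u}h^{-2}=\alpha\ip{X_x}{X_x}+(1-\alpha)\ip{X_y}{X_y}.$$
Write $X=r\Ga+g$. Then $g\perp\ga$, $\av g=0$ and $\av|g|^2=r^2$. Let $g_y^\top$ be the component of $g_y$ orthogonal to $\ga$. Differentiating $\av|g|^2=r^2$ and using the Cauchy--Schwarz inequality gives $\av|g_y^\top|^2\ge r'^2$. Therefore
\begin{align*}
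\av\ip{X_x}{X_x}&=r^2+\df,\\
\av\ip{X_y}{X_y}&=r^2s^2-r'^2+\av|g_y^\top|^2-\av\ip g{\ga'}^2\ge r^2s^2-\av\ip g{\ga'}^2,\\
\av\ip X{\ga'}^2&=\ip{r\Ga}{\ga'}^2+\av\ip g{\ga'}^2.
\end{align*}
Also $\av\ip{X_y}{\ga'}=\ip{(r\Ga)'}{\ga'}$. We add these terms, discard $\alpha\av\ip g{\ga'}^2\ge0$, and compare with \eqref{Egamma}.
\end{proof}

The curve $\Ga$ in this lemma depends on $\ga$, so we cannot simply take the supremum over $\ga$. The next lemma overcomes this. Its proof combines Birkhoff's contraction argument \cite{Bir} with Nash's use of Brouwer's theorem \cite{Nas}.

\begin{lemma}\label{fixed}
Let $\eta\in[0,1]$. There are smooth curves $\ga_k$ and smooth functions $\alpha_k$ with values in $[0,\frac12]$ such that the curves $\Ga_k(y):=\Phi_y(\ga_k(y))$ converge uniformly to a closed curve $\Ga$ in $\Hy^{n+1}$, and
$$\cE_\eta(\Ga)+\limsup_{k\to\infty}\int\alpha_k\,\df(y,\ga_k(y))+(\eta-A_k)_+\le\frac{\cW(F)}{2\pi}.$$
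Here $A_k$ is formed from $\Ga_k,\alpha_k,\ga_k$ by \eqref{pair}.
\end{lemma}

\begin{proof}
Choose a sequence of smooth pairs $(\alpha^i,\ga^i)$ with $0\le\alpha^i\le\frac12$ which is dense in the $C^0\times C^1$ topology. We require that it contains the constant pairs $(0,o)$ for a dense set of points $o$, including $e_0=(1,0)$.

\emph{Step 1: finitely many pairs.} Fix $k$, and let $t=(t_1,\dots,t_k)$ be a probability vector. For $z\in\Hy^{n+1}$ let $\Psi_{y,t}(z)\in\Hy^{n+1}$ be the normalization of
$$\sum_i\frac{t_i\,\ga^i(y)}{-\ip z{\ga^i(y)}}.$$
Let $C$ be a closed ball containing all $\ga^i(y)$, $i\le k$, in its interior. Let $C'\supset C$ be a closed ball containing all sets $\Phi_y(C)$. Then $\Psi_{y,t}$ takes its values in $C$.

Both $\Phi_y$ and $\Psi_{y,t}$ are normalizations of maps $M(z)=\int\zeta/(-\ip\zeta z)\,dm(\zeta)$, where $m$ is a positive measure on future causal vectors. The function $z\mapsto\log(-\ip\zeta z)$ is $1$-Lipschitz for null $\zeta$. For $\zeta\in C$ it is $\kappa$-Lipschitz on $C'$, where $\kappa=\tanh\operatorname{diam}C'<1$. The functions $\log(-\ip\nu{M(z)})$ with $\nu$ future null inherit these Lipschitz constants. Now the distance between the normalizations of $M$ and $\tilde M$ is half the oscillation in $\nu$ of $\log(\ip\nu M/\ip\nu{\tilde M})$. Hence $\Phi_y$ is $1$-Lipschitz, and $\Psi_{y,t}\circ\Phi_y:C\to C$ is a $\kappa$-contraction. Its fixed point $\ga_t(y)$ is smooth in $(y,t)$ by the implicit function theorem.

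Put $\Ga_t(y):=\Phi_y(\ga_t(y))$, and let $(A^i,\xi^i)$ be the test pair along $\Ga_t$ given by $(\alpha^i,\ga^i)$. The fixed point equation says that $\ga_t$ is proportional to $\Ga_t+\sum t_i\xi^i$. Therefore the test pair $\sum t_i(A^i,\xi^i)$ is given by $\ga_t$ and a smooth function $\alpha_t$ with values in $[0,\frac12]$. By concavity, the continuous functions $e_i(t):=E_\eta(\Ga_t;\alpha^i,\ga^i)$ satisfy
$$\bar e(t):=\sum t_ie_i(t)\le E_\eta(\Ga_t;\alpha_t,\ga_t).$$
The map of the simplex which sends $t$ to the normalization of $(t_i+(e_i-\bar e)_+)_i$ has a fixed point. There $e_i\le\bar e$ for some $i$ with $t_i>0$, and this forces $e_i\le\bar e$ for all $i$. Denote the data at this fixed point by $\alpha_k,\ga_k,\Ga_k$. Lemma~\ref{moving} yields
\begin{equation}\label{finite}
E_\eta(\Ga_k;\alpha^i,\ga^i)+\int\alpha_k\,\df(y,\ga_k)+(\eta-A_k)_+\le\frac{\cW(F)}{2\pi}\qquad(i\le k).
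\end{equation}

\emph{Step 2: compactness.} Let $Z_k=(U_k,r_k)$ represent $\Ga_k$ in the hemisphere model centred at $e_0$. By \eqref{Econst} and \eqref{finite} we have $\int|Z_k'|^2\le c_0:=\cW(F)/2\pi+L$ for large $k$. A subsequence converges, uniformly and weakly in $W^{1,2}$, to a curve $Z$ in the closed hemisphere. A change of centre acts by a M\"obius transformation of the closed hemisphere. The bound $c_0$ therefore holds for $Z$ in the models with a dense set of centres, and by continuity in all of them.

Suppose that $Z$ takes a value $\zeta$ on the equator. Assume first that $Z$ is not constant. Then there are arbitrarily close parameters $y_0,y_1$ with $Z(y_0)=\zeta\ne Z(y_1)$. Moving the centre along the ray towards $\zeta$ fixes $\zeta$ and sends $Z(y_1)$ to $-\zeta$ in the limit. This gives $\pi^2\le c_0|y_1-y_0|$, a contradiction. So $Z\equiv\zeta$. But $U_k(y)$ lies in the convex hull of the circle $F(\cdot,y)$, so $\zeta$ lies on every one of these circles. This is impossible, because the fibres of $F$ are finite.

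Thus $Z$ represents a closed curve $\Ga$ in $\Hy^{n+1}$. By \eqref{Egamma}, $E_\eta(\,\cdot\,;\alpha^i,\ga^i)$ is lower semicontinuous under the above convergence. We let $k\to\infty$ in \eqref{finite} and take the supremum over $i$. By density this supremum is $\cE_\eta(\Ga)$.
\end{proof}

\begin{proof}[Proof of Main Theorem I]
Take $\eta$ from Theorem~\ref{curvethm} and apply Lemma~\ref{fixed}. This gives $\cW(F)\ge2\pi\cE_\eta(\Ga)\ge w(b)$.
\end{proof}

\begin{proof}[Proof of Main Theorem II]
The torus $F_b$ has energy $w(b)$. Conversely, suppose that $\cW(F)=w(b)$, and take $\eta>0$ as before. Then the integrals in Lemma~\ref{fixed} tend to zero. Along a subsequence we have $\liminf A_k(y)\ge\eta$ and $\alpha_k\df(y,\ga_k(y))\to0$ for almost every $y$. Since $r_k^2\ge2A_k$, the points $\ga_k(y)$ stay at bounded distance from $\Ga(y)$. Since $\alpha_k\ge A_k$, any accumulation point $\ga$ of them satisfies $\df(y,\ga)=0$. In this gauge $f$ is a round circle parametrized with constant speed. So the lift $Y:=e^{-u}X_0$ has the form
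$$Y(x,y)=\Ga(y)+e_1(y)\cos x+e_2(y)\sin x$$
with $e_1,e_2$ orthonormal in $T_\Ga\Hy^{n+1}$. This holds for almost every $y$, hence for all $y$, and the coefficients are smooth.

The equation $\ip{Y_x}{Y_y}=0$ gives $V\perp e_i$ and $e_1'\perp e_2$. The equation $\ip{Y_y}{Y_y}=1$ then gives $V\perp e_i'$ and $|e_i'|^2=1-s^2$. In particular $s\le1$ and $DV\perp e_i$.

Let $(A,\xi)$ be a smooth test pair along $\Ga$ with $|\xi|<1$, and let $\hat\xi$ be the component of $\xi$ orthogonal to $e_1$ and $e_2$. Let $\ga$ be the normalization of $\Ga+\hat\xi$. Then $\ip Y\ga$ does not depend on $x$, so $\Phi_y(\ga)=\Ga$. Moreover $1-|\hat\xi|^2\ge2A$, $|V\wedge\hat\xi|\le|V\wedge\xi|$ and $DV\cdot\hat\xi=DV\cdot\xi$. Lemma~\ref{moving} with $\alpha=1$ gives
$$\frac{\cW(F)}{2\pi}\ge E_0(\Ga,A,\xi)+\int A(1-s^2)\ge E_\eta(\Ga,A,\xi)+\eta\int(1-s^2).$$
Taking the supremum and using Theorem~\ref{curvethm} we obtain $s\equiv1$. So $e_1$ and $e_2$ are constant, and the periodicity of $Y$ forces $a=0$. Thus $F$ is the torus of revolution of the unit speed curve $\Ga$ in $\Hy^{n-1}$, and $\frac14\int k^2=w(b)/2\pi$ by \eqref{revolution}.

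By \eqref{upper} and Theorem~\ref{curvethm}, this is the least value of $\frac14\int k^2$ among closed curves of length $L$. The convex plane curve $\tilde\Ga$ of Lemma~\ref{major} has curvature at most $k$. So it is a minimizer too, and its curvature is $k$. It satisfies the Euler--Lagrange equation \eqref{ode}, and by Proposition~\ref{elastica} it is congruent to the profile of $F_b$. In particular $k>0$.

Let $\tau$ be the torsion vector of $\Ga$. The products $\ip{\Ga^{(i)}}{\Ga^{(j)}}$ with $i+j\le5$ are determined by $k$, and $\ip{\Ga'''}{\Ga'''}=(1-k^2)^2+k'^2+k^2|\tau|^2$. Taylor's formula gives
$$\cosh d(\Ga(y),\Ga(y+h))-\cosh d(\tilde\Ga(y),\tilde\Ga(y+h))=\frac{k^2|\tau|^2}{720}h^6+O(h^7).$$
The left side is nonpositive by Lemma~\ref{major}. Hence $\tau=0$, and $\Ga$ is congruent to $\tilde\Ga$.
\end{proof}

\section{Minimizing over the centre curve}

Let $m_\eta$ be the infimum of $\cE_\eta$ over all closed curves in all spaces $\Hy^N$. By \eqref{upper} and Proposition~\ref{elastica} we have $m_\eta\le w(b)/2\pi$. The aim of this section is the reverse inequality.

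\begin{theorem}\label{curvethm}
For every $b\ge1$ there is $\eta\in\;]0,1]$ such that $m_\eta=w(b)/2\pi$.
\end{theorem}

We construct a convex minimizer in $\Hy^2$ and a conservation law for it. A maximum principle then shows that its speed is either identically $1$ or everywhere less than $1$. The two cases are treated separately.

A closed curve in $\Hy^2$ is called \emph{convex} if it runs once, monotonically and counterclockwise, around the boundary of a compact convex set. Segments and points are allowed. Uniform limits of convex curves are convex. We use Reshetnyak's majorization theorem \cite{Res} in the following form: for every closed geodesic polygon in $\Hy^N$ there is a convex polygon in $\Hy^2$ with the same side lengths, in which the distance between any two vertices is at least as large. Curvature comparisons like the next lemma go back to Alexander and Bishop \cite{AB}.

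\begin{lemma}\label{major}
For every closed curve $\Ga\in W^{2,2}$ in $\Hy^N$ there is a convex curve $\tilde\Ga\in W^{2,2}$ in $\Hy^2$ with
$$|\tilde V|=|V|,\qquad|D\tilde V|\le|DV|,\qquad d(\tilde\Ga(y),\tilde\Ga(y'))\ge d(\Ga(y),\Ga(y')).$$
\end{lemma}

\begin{proof}
Inscribe in $\Ga$ the polygon with vertices at the multiples $y_i$ of $h=L/j$, and run through each side with constant speed. In normal coordinates at $\Ga(y_i)$ one sees that the jump of the velocity at $y_i$ has norm at most
$$\int(1-|y-y_i|/h)_+\,|DV|\,dy+O(h^2).$$
The majorizing polygon has the same speeds and no smaller interior angles, so its jumps are no larger. Up to isometries, a subsequence of these polygons converges uniformly as $j\to\infty$. Their velocities are bounded in $BV$ and so converge in $L^1$. The limit $\tilde\Ga$ has speed $s$, and the measure $|D\tilde V|$ is at most $|DV|\,dy$. The inequality for the distances passes to the limit.
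\end{proof}

For $V,B\in\R^N$ and $\theta=(A,\xi)\in\R\times\R^N$ put
$$g(V,B;\theta):=A(1-|V|^2)-|V\wedge\xi|^2+B\cdot\xi-(\eta-A)_+,\qquad\ell(V,B):=\max_{\theta\in\cT}g(V,B;\theta).$$
Clearly $\cE_\eta(\Ga)\le\int\ell(V,DV)$ for $\Ga\in W^{2,2}$.

\begin{lemma}\label{smoothing}
If $\cE_\eta(\Ga)<\infty$, there are smooth closed curves $\Ga_j$ such that $\limsup\int\ell(V_j,DV_j)\le\cE_\eta(\Ga)$.
\end{lemma}

\begin{proof}
We use the ball model, and identify tangent vectors with elements of $\R^N$ by the normalized coordinate frame. Then
$$E_\eta(\Ga,\theta)=\int h(\Ga,V;\theta)-V\cdot\xi',$$
where $h$ is locally Lipschitz and concave in $\theta$. Test pairs with $A=0$ show that $V'$ is a finite measure, so $V$ is bounded.

Let $\Ga_j$ be the convolution of the coordinates of $\Ga$ with an even mollifier $\rho_j$. Then $\Ga_j\to\Ga$ uniformly, and the $V_j$ are bounded and converge to $V$ in $L^1$. The conformal factor along $\Ga$ is Lipschitz, so the product rule gives $V_j'-\rho_j*V'\to0$ in $L^1$. For measurable $\theta$ with values in $\cT$, Jensen's inequality now gives
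\begin{align*}
\int g(V_j,DV_j;\theta)&=\iint\rho_j(y-y')\,h\bigl(\Ga(y'),V(y');\theta(y)\bigr)\,dy\,dy'-\int V\cdot(\rho_j*\xi)'+o(1)\\
&\le E_\eta(\Ga,\rho_j*\theta)+o(1).
\end{align*}
The error is uniform in $\theta$, and $\rho_j*\theta$ is a test pair along $\Ga$. We choose $\theta$ to be a pointwise maximizer.
\end{proof}

In $\Hy^2$ let $J$ be the rotation by $\pi/2$, and regard $V\wedge\xi=JV\cdot\xi$ as a number. For a test pair we abbreviate
$$\si:=V\wedge\xi,\qquad\beta:=V\cdot\xi,\qquad R:=1-|\xi|^2,\qquad S:=\Ga+\xi.$$
We shall use the identities $\si JV=s^2\xi-\beta V$ and $\si J\xi=\beta\xi-|\xi|^2V$.

\begin{proposition}\label{exist}
For each $\eta\in[0,1]$ there are a convex curve $\Ga$ in $\Hy^2$ with $\Ga(0)=e_0$ and a test pair $(A,\xi)$ such that
$$E_\eta(\Ga,A,\xi)=\cE_\eta(\Ga)=m_\eta.$$
Moreover there are a constant $P\in\R^{2,1}$ and a vector field $\delta$ along $\Ga$ with
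\begin{equation}\label{law}
P=\si S+\delta,\qquad D\xi=\si J\xi-J\delta-2AV.
\end{equation}
The vector $P$, the $BV$ norm of $V$ and the Lipschitz norm of $\xi$ are bounded independently of $\eta$.
\end{proposition}

\begin{proof}
For $0<\ep\le1$ define
$$\ell_\ep(V,B):=\max_{\theta\in\R\times\R^N}\Bigl(g(V,B;\theta)-\ep|\theta|^2-\frac1\ep\dist(\theta,\cT)^2\Bigr).$$
The maximizer $\theta$ is unique. So $\ell_\ep$ is $C^1$, and its derivatives are those of $g$ at $\theta$. For bounded $V$, the function $\ell_\ep$ is convex and of quadratic growth in $B$, and $\theta$ grows at most linearly in $B$. We have $\ell_\ep\ge\ell-\ep$, and $\ell_\ep\to\ell$ locally uniformly. Finally, $\ell_\ep$ depends only on $|V|$, $V\cdot B$ and $|B|$. It is even and convex in the component of $B$ normal to $V$, and hence nondecreasing in $|B|$ when $|V|$ and $V\cdot B$ are fixed. So $\int\ell_\ep(V,DV)$ does not increase when $\Ga$ is replaced by $\tilde\Ga$.

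\emph{Step 1: minimizers of the regularized problem.} Suppose that $\int\ell_\ep(V,DV)\le C$. The choice $A=0$, $\xi=\pm V/s$ bounds $\int|s'|$. Next take $\alpha=0$ and $o=\Ga(0)$ in \eqref{Econst}. Since $1/r$ is at most the hyperbolic cosine of the arc length, this bounds $(\min s)\tanh(L\min s)$. Hence $s$ is bounded. The choice $A=0$, $\xi=DV/|DV|$ then bounds $\int|DV|$. All these bounds are independent of $\ep$ and $\eta$.

By the direct method, $\int\ell_\ep(V,DV)$ attains its minimum $m_{\eta,\ep}$ among closed $W^{2,2}$ curves in $\Hy^2$. We may take the minimizer $\Ga_\ep$ convex, with $\Ga_\ep(0)=e_0$. Lemmas~\ref{major} and~\ref{smoothing} give $\limsup_{\ep\to0}m_{\eta,\ep}\le m_\eta$.

\emph{Step 2: the conservation law.} We omit the index $\ep$ and let $\theta=(A,\xi)$ be the pointwise maximizer along $\Ga$. A variation field $\phi$ changes $V$ by $D\phi$ and $DV$ by $D^2\phi-s^2\phi+(\phi\cdot V)V$. The Euler--Lagrange equation is therefore
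\begin{equation}\label{EL}
D\Pi=\si JV,\qquad\text{where }\Pi:=D\xi+2AV-2\si J\xi,
\end{equation}
in the sense of distributions. It shows that $\xi\in W^{1,1}$. The terms subtracted from $g$ are invariant under rotations of $\xi$, so maximality gives $DV\wedge\xi=-2\si\beta$. Hence $\si'=V\wedge\Pi$. Together with \eqref{EL} this says that $P:=\si\Ga+J\Pi$ is constant. This is \eqref{law} with $\delta:=J\Pi-\si\xi$.

\emph{Step 3: the limit $\ep\to0$.} Let $\bar\theta$ be the point of $\cT$ nearest to $\theta$. On the segment from $\bar\theta$ to $\theta$ the maximized function is strongly concave, and this gives
$$\ell_\ep\ge g(V,DV;\bar\theta)-\ep+\ep^{-1}|\theta-\bar\theta|^2.$$
Hence $\int|\theta-\bar\theta|^2\le C\ep$, and $\theta$ is bounded in $L^2$. Then $D\Pi$ is bounded in $L^2$ by \eqref{EL}. Pairing the definition of $\Pi$ with a cut-off parallel field bounds $\Pi$ itself, and therefore $P$. It follows that $\xi$ is bounded in $W^{1,1}$, then in $L^\infty$, and then in $W^{1,2}$.

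Along a subsequence, $\Ga_\ep$ and $\xi_\ep$ converge uniformly, $V_\ep$ converges in $L^2$, $A_\ep$ and $D\xi_\ep$ converge weakly in $L^2$, and $P_\ep$ converges. The limit $(A,\xi)$ is a test pair along a convex curve $\Ga$. It satisfies \eqref{law}, and so $\xi$ is Lipschitz. We have $\cE_\eta(\Ga)\le\liminf m_{\eta,\ep}$, because $E_\eta$ is continuous in the curve for a test pair with fixed frame components. We also have $E_\eta(\Ga,A,\xi)\ge\limsup m_{\eta,\ep}$, because $-\int(\eta-A)_+$ is weakly upper semicontinuous and the other terms converge. With Step~1 this proves the proposition.
\end{proof}

\begin{lemma}\label{maxprinciple}
Let $(A,\xi)$ be a test pair along a Lipschitz closed curve in $\Hy^2$. Suppose that \eqref{law} holds and that $E_0(\Ga,A,\xi)>0$. Then $\int A>0$, and $R>0$ everywhere.
\end{lemma}

\begin{proof}
The constancy of $P$ gives $D(\si\xi+\delta)=-\si V$. So $G:=\xi\wedge\delta=\xi\wedge(\si\xi+\delta)$ is Lipschitz, and \eqref{law} yields
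\begin{gather*}
R'=-2G+4A\beta,\qquad G'=|\delta|^2+\si^2R-2A(\si^2+V\wedge\delta),\\
E_0(\Ga,A,\xi)=\int A(1+s^2)-V\wedge\delta.
\end{gather*}
If $A\equiv0$, then $\int G'=0$ forces $\delta\equiv0$, and so $E_0=0$. Hence $\int A>0$.

Since $0\le2A\le R$, we have $|R'+2G|\le CR$ and $G'\ge-CR$. Suppose that $R(y_0)=0$. Then $G(y_0)=0$, for otherwise $R$ would change sign at $y_0$. So $R'\le CR+2C\int_{y_0}^yR$ for $y\ge y_0$. Gronwall's inequality gives $R\equiv0$ and hence $A\equiv0$, a contradiction.
\end{proof}

\begin{proposition}\label{dichotomy}
There is $\eta\in\;]0,1]$ for which the data of Proposition~\ref{exist} satisfy $R>2\eta$ and one of the following:
\begin{itemize}
\item[\rm(a)] $s\equiv1$, $DV=2\si JV$ and $m_\eta=\int\si^2$;
\item[\rm(b)] $s<1$ everywhere, $A=R/2$ and $DV=(1+s^2)\xi-2\beta V$.
\end{itemize}
\end{proposition}

\begin{proof}
As $\eta\to0$, a subsequence of the data converges as in Step~3 above. The limit satisfies \eqref{law} and $E_0(\Ga,A,\xi)\ge\cE_0(\Ga)$, and $\cE_0(\Ga)>0$ by \eqref{Econst}. Lemma~\ref{maxprinciple} applies to it. So for some small $\eta>0$ we have $R>2\eta$ everywhere and $\int A>\eta L$. We fix such an $\eta$.

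Almost everywhere, $A$ maximizes $A(1-s^2)-(\eta-A)_+$ on $[0,R/2]$. Thus $A=R/2$ where $s<1$, $A\ge\eta$ where $s=1$, and $A\le\eta$ where $s>1$. As long as $R>2\eta$, the maximal value is $\frac12(1-s^2)_+R$ plus a function of $s$. So $\xi$ is an unconstrained local maximizer of $\int\frac12(1-s^2)_+R-\si^2-V\cdot D\xi$, which means that
$$DV=(1-s^2)_+\,\xi+2\si JV.$$
Hence $V$ is Lipschitz and $(s^2)'=2\beta(1-s^2)_+$. By uniqueness for this equation, either $s<1$ everywhere or $s$ is a constant $\ge1$. A constant $s>1$ contradicts $\int A>\eta L$. The two remaining cases are (a) and (b).
\end{proof}

In case (b) the data solve a smooth system of ordinary differential equations, so they are smooth.

\begin{lemma}\label{delta}
In case {\rm(b)} the curve $\ga:=S/\sqrt R$ is constant.
\end{lemma}

\begin{proof}
With $A=R/2$, equation \eqref{law} gives
\begin{equation}\label{slow}
S'=\beta S-J\delta,\qquad\si'=-\si\beta-V\cdot\delta,\qquad D\delta=(V\cdot\delta)\xi+\si J\delta.
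\end{equation}
So it suffices to show that $\delta\equiv0$. Suppose not. By the last equation $\delta$ has no zeros, and hence $P\ne0$. The first equation gives
\begin{equation}\label{det}
\det(P,S,S')=\det(S,\delta,J\delta)=|\delta|^2>0.
\end{equation}
Thus the image of $S$ in the plane $\R^{2,1}/\R P$ is a closed curve which turns monotonically around the origin. If $P$ were not timelike, there would be a nonzero causal vector $\nu\perp P$. The linear form $\ip\nu\cdot$ does not vanish on timelike vectors, so the image of $S$ would stay in a half-plane. Therefore $P$ is timelike, and $\si=-\ip P\Ga$ has no zeros. In particular $V\ne0$. Since $V\wedge DV=(1+s^2)\si$ and $\Ga$ is convex, $\si>0$ and $P$ points to the future.

Orthogonal projection onto $P^\perp$ is an oriented chart of $\Hy^2$. In this chart $V$ has winding number $1$, because $\Ga$ is a simple closed curve. The projection of $\delta$ equals that of $-\si S$, which has positive winding number by \eqref{det}. So the plane curve
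$$(\delta_1,\delta_2):=(V\cdot\delta,V\wedge\delta)$$
has winding number $\ge0$ about the origin.

On the other hand, $(s^2)'=2\beta(1-s^2)$ and \eqref{slow} give
$$\bigl(\si/\sqrt{1-s^2}\bigr)'=-\delta_1/\sqrt{1-s^2}.$$
So $\delta_1$ has a zero. At each zero we have $\xi\cdot\delta=\si\delta_2/s^2$, and therefore
$$\delta_1'=(1+s^2)\,\xi\cdot\delta-\si\delta_2=\si\delta_2/s^2.$$
Thus $(\delta_1,\delta_2)$ meets the vertical axis, and it always crosses it clockwise. Its winding number is negative, a contradiction.
\end{proof}

\begin{proposition}\label{slowcase}
In case {\rm(b)} we have $m_\eta=L/2$.
\end{proposition}

\begin{proof}
Let $o$ be the constant value of $\ga$. For any smooth curve, write $r\Ga=o+U$ and $\xi=ro-\Ga$, and put
$$\mu:=(1+s^2)r^2,\qquad Q:=DV-(1+s^2)\xi+2\beta V.$$
Using $r'=\beta r$ one finds
\begin{equation}\label{Upp}
U''=(r''-r)\Ga+\mu o+rQ.
\end{equation}
Our curve has $Q=0$, so
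$$r''=(1-\mu)r,\qquad U''=-\mu U.$$
The quantities $\kappa:=r^2(1-s^2)>0$ and $\omega:=U\wedge U'$ are constant, and $\mu=2r^2-\kappa$. By \eqref{Econst} we have $m_\eta=\frac12\int\mu$. If $r$ is constant, then $\mu=1$ and we are done. We assume that $r$ is not constant and derive a contradiction.

\emph{The case $\omega\ne0$.} The polar angle $\vartheta$ of $U$ is strictly monotone, and its total change is $2\pi$ by convexity. From $|Z'|^2=r^2-\kappa$ we get $r'^2+\omega^2=(r^2-\kappa)(1-r^2)$. So $z:=1/(1-r^2)$ satisfies
$$\Bigl(\frac{dz}{d\vartheta}\Bigr)^2=4r^2(z-z_1)(z_2-z),\qquad z_1z_2=\frac1{\omega^2},\quad z_1+z_2=\frac{1-\kappa}{\omega^2}.$$
Substitute $z=z_1\cos^2\phi+z_2\sin^2\phi$. The change of $\vartheta$ over one period of $r$ is then $\int_0^\pi d\phi/r$, which exceeds $\pi$. Since $r^{-2}=1+1/(z-1)$, we have
$$\frac1\pi\int_0^\pi\frac{d\phi}{r^2}=1+\frac1{\sqrt{(z_1-1)(z_2-1)}}=1+\frac1{\sqrt{1+\kappa/\omega^2}}<2.$$
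So the change over one period lies in $]\pi,\sqrt2\,\pi[$. No multiple of it equals $2\pi$.

\emph{The case $\omega=0$.} Now $U=(v,0)$ in suitable coordinates, with $v^2+r^2=1$. The function $\psi:=v'r-vr'=v'/r$ is not identically zero. It satisfies $\psi'=-vr$ and $\psi''=(1-2r^2)\psi$. Thus $r$ and $\psi$ are periodic eigenfunctions of $-d^2/dy^2-\mu$, with the distinct negative eigenvalues $-1$ and $\kappa-1$. Their span contains a nonzero function orthogonal to $\mu$. So the first positive eigenvalue $\nu$ of the periodic problem $-\zeta''=\nu\mu\zeta$ is less than $1$. Let $\zeta$ be an eigenfunction, and let $\Ga_t$ be the curve with Klein coordinate $(v,t\zeta)$. We show that $\cE_\eta(\Ga_t)<m_\eta$ for small $t\ne0$.

Since the speed is less than $1$, $\ell(V,DV)$ is at most the unconstrained maximum in $\xi$ of
$$\tfrac12(1-s^2)(1-|\xi|^2)-|V\wedge\xi|^2+DV\cdot\xi.$$
This is a quadratic function with Hessian $-M$, where $M=(1+s^2)I-2V\otimes V>0$. Its gradient at $ro-\Ga$ is $Q$. With \eqref{Econst} we obtain
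$$\cE_\eta(\Ga_t)\le\frac12\int(r_t^2+|Z_t'|^2)+\frac12\int Q_t\cdot M_t^{-1}Q_t.$$
As $r_t=r-t^2\zeta^2/2r+O(t^4)$, the first term is $m_\eta+\frac{t^2}2\int(\zeta'^2-\mu\zeta^2)+O(t^4)$. By \eqref{Upp} and the reflection symmetry $t\mapsto-t$, the vector $Q_t$ is, up to $O(t^2)$, the unit normal of the geodesic containing $\Ga$ times $t(\zeta''+\mu\zeta)/r$. Hence
$$\cE_\eta(\Ga_t)-m_\eta\le\frac{t^2}2\int\Bigl(\zeta'^2-\mu\zeta^2+\frac{(\zeta''+\mu\zeta)^2}\mu\Bigr)+O(t^3)=\frac{t^2}2\,\nu(\nu-1)\int\mu\zeta^2+O(t^3).$$
This is negative for small $t\neq0$, which contradicts the definition of $m_\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{curvethm}]
Take $\eta$ from Proposition~\ref{dichotomy}. In case (b), Propositions~\ref{slowcase} and~\ref{elastica} give
$$m_\eta=\pi b\ge\frac\pi2\Bigl(b+\frac1b\Bigr)\ge\frac{w(b)}{2\pi}.$$
In case (a) the curve $\Ga$ is convex, with unit speed and curvature $2\si$. Write $P=\si\Ga+P_1V+P_2JV$. Then $P'=0$ reads
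$$P_1=-\si',\qquad P_2'=2\si\si',\qquad\si''=\si-2\si P_2.$$
So $P_2=\si^2+\lambda$ for a constant $\lambda$, and $\si$ solves \eqref{ode}. Proposition~\ref{elastica} gives $m_\eta=\int\si^2\ge w(b)/2\pi$.
\end{proof}

\section{Homogeneous and Delaunay examples}\label{examples}

A unit speed closed curve $\Ga$ of length $L=2\pi b$ in $\Hy^{n-1}$ gives a map $Y=(\Ga(y),\cos x,\sin x)$ into the light cone of $\R^{n+1,1}$. It represents a conformal immersion $F_\Ga$ of $\R^2/\Lambda_{0b}$, the torus of revolution with profile $\Ga$. For any conformal immersion the lift $Y=e^{-u}X_0$ satisfies $\ip{\Delta Y}{\Delta Y}=4(1+|H|^2)e^{2u}+4\Delta u$. In the present case the left side is $k^2$, and we recover the well-known formula
\begin{equation}\label{revolution}
\cW(F_\Ga)=\frac\pi2\int k^2=2\pi\int\si^2,\qquad\si:=k/2.
\end{equation}
In $\Hy^2$ the critical points of $\int(\si^2-\lambda)$, with free length, are the elastic curves
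\begin{equation}\label{ode}
\si''=(1-2\lambda-2\si^2)\si.
\end{equation}
Their study by means of a conserved vector is due to Langer and Singer \cite{LSa,LSb}. We include a proof of what we need.

\begin{proposition}\label{elastica}
For $b>\sqrt3$ the equations \eqref{pq} have exactly one solution. The function $w$ of the introduction increases strictly from $2\pi^2$ to $8\pi$, and $w(b)<\pi^2(b+1/b)$ for $b>\sqrt3$.

For each $b\ge1$ there is a closed curve $\Ga_b$ in $\Hy^2$ of length $2\pi b$ with $\int\si^2=w(b)/2\pi$. Every convex unit speed curve of length $2\pi b$ which solves \eqref{ode} for some $\lambda$ satisfies $\int\si^2\ge w(b)/2\pi$, with equality only if it is congruent to $\Ga_b$.
\end{proposition}

\begin{proof}
The circle of length $2\pi b$ has $k^2=1+b^{-2}$, so $2\pi\int\si^2=\pi^2(b+1/b)$. For $b\le\sqrt3$ we let $\Ga_b$ be this circle.

\emph{Step 1: nonconstant solutions.} Let $\si$ be a positive nonconstant solution of \eqref{ode}, with minimum $\si_1$ and maximum $\si_2$. Put $p:=\si_2+\si_1$ and $q:=\si_2-\si_1$. Then
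$$\si'^2=(\si_2^2-\si^2)(\si^2-\si_1^2),\qquad\lambda=\tfrac12-\tfrac14(p^2+q^2).$$
The vector $P:=\si\Ga-\si'V+(\si^2+\lambda)JV$ is constant, and
$$c:=-\ip PP=\tfrac14(1-q^2)(p^2-1).$$
So $P$ is timelike exactly if $q<1<p$, and we assume this. The function $v:=\si'/\si$ has the same least period as $\si$, and $v'^2=(q^2-v^2)(p^2-v^2)$. With $v=q\sin\phi$ we see that this period is the first integral in \eqref{pq}. In particular it exceeds $2\pi/p$. The substitution $\si^2=\si_1^2\cos^2\chi+\si_2^2\sin^2\chi$ shows that the integral of $\si^2$ over one period is half the perimeter of the ellipse with semi-axes $\si_1,\si_2$. This is at least $\pi p/2>\pi/2$.

The projection of the normal $JV$ to $P^\perp$ turns with angular velocity
$$\frac{2\sqrt c\,\si^2}{c+(\si^2+\lambda)^2}=\frac{2\sqrt c}{1-v^2}.$$
The angle $\Theta$ through which it turns in one period is therefore the second integral in \eqref{pq}. The shift by one period acts on $\Ga$ as the rotation about $P$ through $\Theta$. The substitution $\tan\psi=\sqrt{1-q^2}\tan\phi$ gives
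\begin{equation}\label{Theta}
\Theta=\int_0^{2\pi}\sqrt{\frac z{1+z}}\,d\psi,\qquad z:=(p^2-1)\Bigl(\cos^2\psi+\frac{\sin^2\psi}{1-q^2}\Bigr).
\end{equation}
Thus $\Theta$ has positive derivatives in $p$ and $q$, and it runs from $0$ to $2\pi$ as $p$ runs through $]1,\infty[$.

If $\Theta\le\pi$, then $\min z<\frac13$, that is $p^2<\frac43$. If $\Theta=\pi$, then also $\max z>\frac13$, which implies $p^2+q^2>\frac43$. If $p^2+q^2\ge2$, then $z>\sin^2\psi$ almost everywhere, and
$$\Theta>\int_0^{2\pi}\frac{|\sin\psi|\,d\psi}{\sqrt{1+\sin^2\psi}}=\pi.$$
Hence $\Theta=\pi$ implies $0<\lambda<\frac16$.

\emph{Step 2: the two-lobed curves.} The equation $\Theta=\pi$ defines a smooth decreasing function $p(q)$ on $]0,1[$. It tends to $2/\sqrt3$ as $q\to0$ by \eqref{Theta}, and to $1$ as $q\to1$ because $p^2+q^2<2$. The corresponding curve closes after two periods. Its length $2\pi b$ is given by the first equation in \eqref{pq}, so $b$ increases strictly from $\sqrt3$ to $\infty$ with $q$. This defines $\Ga_b$ for $b>\sqrt3$, and $\int\si^2=w(b)/2\pi$ by Step~1.

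The perimeter of the ellipse tends to $2\pi/\sqrt3$ as $q\to0$ and to $4$ as $q\to1$. So $w$ is continuous and tends to $8\pi$. Since $\Ga_b$ is critical for $\int(\si^2-\lambda)$, we have $w'(b)=4\pi^2\lambda$. For $b>\sqrt3$ it follows that $0<w'(b)<2\pi^2/3<\pi^2(1-b^{-2})$. This proves the assertions about $w$.

\emph{Step 3: convex solutions.} Let $\Ga$ be a convex solution other than a circle. Then $\si\ge0$, and so $\si>0$ by \eqref{ode}. The function $\si$ has two critical points per period. The four vertex theorem holds for simple closed curves in $\Hy^2$, since vertices are M\"obius invariant. Therefore $\Ga$ consists of $j\ge2$ periods.

The shift by one period is then an isometry of order $j$, and so a rotation about a point inside $\Ga$. It fixes $P$. Hence $P$ is timelike and represents this point. The projections of $\Ga$ and $JV$ to $P^\perp$ have negative scalar product, so both wind once around the origin. Thus $\Theta=2\pi/j\le\pi$.

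Step~1 now gives $p<2/\sqrt3$ and $2\pi b>4\pi/p>2\sqrt3\,\pi$. So for $b\le\sqrt3$ the circle is the only convex solution. For $b>\sqrt3$ the circle has energy greater than $w(b)$ by Step~2. If $j\ge3$, then $\int\si^2>3\pi/2>4>w(b)/2\pi$. If $j=2$, then $\Ga$ is congruent to $\Ga_b$.
\end{proof}

The tori $F_{\Ga_b}$ are the tori $F_b$ of the introduction. For the circles this is clear. For $b>\sqrt3$ the mean curvature sphere of $F_{\Ga_b}$ is represented by the unit vector $JV+\si Y$, whose product with $P/\sqrt c$ is the constant $\lambda/\sqrt c$. So in the round $3$-sphere centred at $P$ the torus has constant mean curvature, and its profile has two lobes.

\begin{thebibliography}{HHN19b}

\bibitem[AB96]{AB} S.~B. Alexander and R.~L. Bishop, \emph{Comparison theorems for curves of bounded geodesic curvature in metric spaces of curvature bounded above}, Differential Geom. Appl. \textbf{6} (1996), 67--86.

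\bibitem[Amm99]{Amm} B.~Ammann, \emph{The Willmore conjecture for immersed tori with small curvature integral}, arXiv:math/9906065.

\bibitem[Bir57]{Bir} G.~Birkhoff, \emph{Extensions of Jentzsch's theorem}, Trans. Amer. Math. Soc. \textbf{85} (1957), 219--227.

\bibitem[HHN19a]{HHNa} L.~Heller, S.~Heller and C.~B. Ndiaye, \emph{Rectangular constrained Willmore minimizers and the Willmore conjecture}, arXiv:1901.05664.

\bibitem[HHN19b]{HHNb} L.~Heller, S.~Heller and C.~B. Ndiaye, \emph{Stability properties of 2-lobed Delaunay tori in the 3-sphere}, arXiv:1903.11830.

\bibitem[HN19]{HN} L.~Heller and C.~B. Ndiaye, \emph{Candidates for non-rectangular constrained Willmore minimizers}, arXiv:1902.09572.

\bibitem[HP17]{HP} L.~Heller and F.~Pedit, \emph{Towards a constrained Willmore conjecture}, arXiv:1705.03217.

\bibitem[KL12]{KL} E.~Kuwert and Y.~Li, \emph{$W^{2,2}$-conformal immersions of a closed Riemann surface into $\R^n$}, Comm. Anal. Geom. \textbf{20} (2012), 313--340.

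\bibitem[LS84a]{LSa} J.~Langer and D.~Singer, \emph{Curves in the hyperbolic plane and mean curvature of tori in 3-space}, Bull. London Math. Soc. \textbf{16} (1984), 531--534.

\bibitem[LS84b]{LSb} J.~Langer and D.~Singer, \emph{The total squared curvature of closed curves}, J. Differential Geom. \textbf{20} (1984), 1--22.

\bibitem[LY82]{LY} P.~Li and S.-T. Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. \textbf{69} (1982), 269--291.

\bibitem[MN14]{MN} F.~C. Marques and A.~Neves, \emph{Min-max theory and the Willmore conjecture}, Ann. of Math. \textbf{179} (2014), 683--782.

\bibitem[MR86]{MR} S.~Montiel and A.~Ros, \emph{Minimal immersions of surfaces by the first eigenfunctions and conformal area}, Invent. Math. \textbf{83} (1986), 153--166.

\bibitem[Nas51]{Nas} J.~Nash, \emph{Non-cooperative games}, Ann. of Math. \textbf{54} (1951), 286--295.

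\bibitem[NS14]{NS} C.~B. Ndiaye and R.~M. Sch\"atzle, \emph{Explicit conformally constrained Willmore minimizers in arbitrary codimension}, Calc. Var. Partial Differential Equations \textbf{51} (2014), 291--314.

\bibitem[NW26]{NW} R.~Ni and P.~Wang, \emph{The Willmore conjecture for 2-tori in the $n$-sphere}, arXiv:2612.14351.

\bibitem[Res68]{Res} Yu.~G. Reshetnyak, \emph{Inextensible mappings in a space of curvature no greater than $K$}, Siberian Math. J. \textbf{9} (1968), 683--689.

\bibitem[Riv13]{Riv} T.~Rivi\`ere, \emph{Lipschitz conformal immersions from degenerating Riemann surfaces with $L^2$-bounded second fundamental forms}, Adv. Calc. Var. \textbf{6} (2013), 1--31.

\bibitem[Sch02]{Sch} M.~U. Schmidt, \emph{A proof of the Willmore conjecture}, arXiv:math/0203224.

\bibitem[Wil65]{Wil} T.~J. Willmore, \emph{Note on embedded surfaces}, An. \c Sti. Univ. ``Al. I. Cuza'' Ia\c si Sec\c t. I a Mat. \textbf{11B} (1965), 493--496.

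\end{thebibliography}
\end{document}
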